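\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{thAa}{Theorem A1}
\newtheorem*{thAb}{Theorem A2}
\newtheorem*{thAc}{Theorem A3}
\newtheorem{propos}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\Ca}{\mathcal C}
\newcommand{\nn}{\mathsf n}

\begin{document}

\title[Discrete balayage and the P\'olya--Valiron problem]{Discrete balayage of finite genus on a system of rays and the P\'olya--Valiron problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

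\begin{abstract}
We introduce a discrete analogue of balayage of finite genus on a system of rays. It replaces the Riesz measure of a subharmonic function by a complex charge whose Cauchy transform controls the growth of the function. We use it to find the order of magnitude of the best constant in the P\'olya--Valiron inequality $\limsup n(r,f)/\log M(r,f)\geq C(\rho)$ for entire functions of nonintegral order $\rho>1$:
\[
1/C(\rho)\asymp |\sin\pi\rho|^{-1}+\sqrt{\log\rho}.
\]
This answers a question of Shea and Wainger. The value of $C(\rho)$ that they conjectured is shown to be wrong for every such $\rho$. We also prove that Nevanlinna's conjecture on the zeros and poles of meromorphic functions is asymptotically true for large orders.

Bibliography: 17 titles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Origins and subject of the study}
The symbols $M(r,f)$, $N(r,a,f)$ and $T(r,f)$ have their usual meaning, $n(r,f)$ counts the zeros of $f$ in $|z|\leq r$, and $[x]$ is the integer part of $x$. The constants implied by $\lesssim$, $\gtrsim$, $\asymp$ and $O(\cdot)$ are \emph{absolute}, unless a dependence is shown by a subscript.

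An entire function of nonintegral order $\rho$ cannot be large without having many zeros. This is measured by the constant
\begin{equation}\label{defC}
C(\rho):=\inf_f\ \limsup_{r\to\infty}\frac{n(r,f)}{\log M(r,f)},
\end{equation}
where $f$ runs over the entire functions of order $\rho$. Valiron \cite{Val} and P\'olya \cite{Pol} proved that $C(\rho)=\pi^{-1}\sin\pi\rho$ for $0<\rho<1$. For $\rho>1$ the classical estimates are
\begin{equation}\label{old}
\frac{\pi}{|\sin\pi\rho|}\leq\frac1{C(\rho)}\leq\frac{\pi}{|\sin\pi\rho|}+O(1+\log\rho);
\end{equation}
see \cite[(3)]{SW}. The left inequality comes from the Lindel\"of functions, whose zeros lie on one ray. Shea and Wainger \cite{SW} conjectured that it is an equality, and pointed out that even the order of magnitude of $C(\rho)$ for large $\rho$ was unknown. Using singular integrals, they removed the logarithm for a class of functions with radially distributed zeros. We know of no improvement of \eqref{old} for unrestricted zeros. Here we determine the order of magnitude, and it agrees with neither side of \eqref{old}.

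Our construction resembles the balayage of genus $q$ of Khabibullin, Shmeleva and Abdullina \cite{KSA}. They sweep a measure onto rays with the kernel
\begin{equation}\label{Pq}
\frac1\pi\Im\Bigl(\Bigl(\frac tz\Bigr)^{q}\frac1{t-z}\Bigr).
\end{equation}
Because of the factor $(t/z)^q$, the result is a charge rather than a positive measure. The growth of the function along a ray is then read off from a Hilbert transform associated with this charge \cite[Theorem 9]{KSA}.

In \eqref{defC} the relevant ray changes with $r$, and all constants must be uniform in $\rho$. We therefore use an approximate, discrete construction. Each mass is moved to one nearby node on a system of rays with angular step $2\pi/\rho$, and is multiplied by the analogue of $(t/z)^q$. The charge obtained is complex, and the Hilbert transform becomes a Cauchy transform. Moreover, the operation can be reversed, so it yields examples as well as estimates.

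We estimate the Cauchy transform by Melnikov's curvature identity \cite{Mel}, \cite{MV}. Anderson and Eiderman \cite{AE} used curvature to obtain a sharp factor $\sqrt{\log n}$ in the Macintyre--Fuchs problem on logarithmic derivatives of polynomials of degree $n$, and the square root below has the same origin. Computing the curvature of a Cantor set scale by scale is also a known device; see \cite{Mat}.

Subsection \ref{main} states the results for entire and meromorphic functions. The tools are developed in \S\S\,\ref{sK}--\ref{sB} and applied in \S\,\ref{sG}. The last section concerns the related problem of Nevanlinna.

\subsection{Results for entire and meromorphic functions}\label{main}

\subsubsection{The order of magnitude of the P\'olya--Valiron constant}

\begin{thAa}
There are absolute constants $a_0,A_0>0$ such that for every nonintegral $\rho>1$
\[
\max\Bigl\{\frac{\pi}{|\sin\pi\rho|},\ a_0\sqrt{\log\rho}\Bigr\}\leq\frac1{C(\rho)}\leq\frac{\pi}{|\sin\pi\rho|}+A_0\sqrt{\log2\rho}.
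\]
In particular,
\[
C(\rho)\asymp\frac{|\sin\pi\rho|}{1+|\sin\pi\rho|\sqrt{\log\rho}}.
\]
\end{thAa}

We derive Theorem A1 in Subsection \ref{pA1} from Theorems \ref{thU} and \ref{thL}. The upper bound holds for subharmonic functions as well.

\subsubsection{The Shea--Wainger conjecture}
Theorem A1 refutes the conjecture for large half-integers $\rho$, for instance. It fails for small orders too.

\begin{thAb}
For every nonintegral $\rho>1$ we have $C(\rho)<\pi^{-1}|\sin\pi\rho|$.
\end{thAb}

The proof, in Subsection \ref{pA2}, is a short computation with zeros on a logarithmic spiral. Such functions are well known (see, e.g., \cite{Bal}), but we have not seen this consequence recorded.

\subsubsection{Nevanlinna's constant}
Nevanlinna \cite{Nev} asked for the value of
\[
k(\rho):=\inf_f\ \limsup_{r\to\infty}\frac{N(r,0,f)+N(r,\infty,f)}{T(r,f)},
\]
where $f$ runs over the meromorphic functions of order $\rho$. With $q=[\rho]$, the Lindel\"of functions give
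\[
k(\rho)\leq k_0(\rho):=
\begin{cases}
|\sin\pi\rho|/(q+|\sin\pi\rho|),& q<\rho\leq q+\frac12,\\
|\sin\pi\rho|/(q+1),& q+\frac12<\rho<q+1.
\end{cases}
\]
Equality is conjectured \cite[Problem 1.8]{HL}. It is known for $\rho<1$ \cite{EF}. The conjectured inequality also holds for entire functions with zeros on a ray \cite{HW}, and for $\rho$ slightly greater than $1$ under a regularity assumption \cite{Mil}. The best general bound known to us is that of Miles and Shea \cite{MS}, $k(\rho)\geq0.9\,|\sin\pi\rho|/(\rho+1)$.

\begin{thAc}
For every nonintegral $\rho>1$,
\[
\frac{\rho}{|\sin\pi\rho|}\leq\frac1{k_0(\rho)}\leq\frac1{k(\rho)}\leq\frac{\rho}{|\sin\pi\rho|}+O(1).
\]
In particular, $k(\rho)/k_0(\rho)\to1$ as $\rho\to\infty$.
\end{thAc}

Theorem A3 follows from Theorem \ref{thN}; see Subsection \ref{pA3}. We do not prove the exact equality $k=k_0$, nor do we find the exact value of $C(\rho)$.

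\section{The kernel of finite genus}\label{sK}

\subsection{Canonical potentials}
From now on $\rho>1$ is nonintegral and $q:=[\rho]$. Let $\kappa\in\{q,q+1\}$ be the integer nearest to $\rho$, with $\kappa=q$ in case of a tie, and put $\delta:=|\rho-\kappa|$. Then $\kappa\asymp q\asymp\rho$ and
\begin{equation}\label{del}
1/\delta\leq\pi/|\sin\pi\rho|.
\end{equation}
For a real charge $\nu$ on $\CC$ we write $\nu^{\rad}(r):=\nu(\{|\zeta|\leq r\})$. We say that $\nu$ has order $\rho$ if $\limsup_{r\to\infty}\log|\nu|^{\rad}(r)/\log r=\rho$. If such a charge is carried by $\{|\zeta|>1\}$, we put
\[
U^\nu(z):=\int K_q(z/\zeta)\,d\nu(\zeta),\qquad K_k(w):=\log|1-w|+\Re\sum_{m=1}^k\frac{w^m}m.
\]

We use the Weierstrass--Hadamard theorem \cite[4.2]{HK} in the following form. Let $v$ be subharmonic of order $\rho$, or let $v=\log|f|$ with $f$ meromorphic of order $\rho$. Let $\nu$ be the restriction of its Riesz charge $\nu_v$ to $\{|\zeta|>1\}$. Then $\nu$ has order $\rho$ and
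\begin{equation}\label{WH}
v(z)=U^\nu(z)+O_v(|z|^q),\qquad|z|\geq2.
\end{equation}
Conversely, a canonical product of genus $q$ has order $\rho$ if the counting measure of its zeros does.

\subsection{Estimates of the kernel}

\begin{propos}\label{pK1}
Let $w=e^\lambda$, where $\lambda\neq0$ and $|\Im\lambda|\leq\pi$, and let $d:=\min\{|\lambda|,1\}$. For integers $k\geq0$ and positive $\beta\in[k,k+1]$,
\begin{equation}\label{K1}
|K_k(w)|\lesssim\frac{|w|^\beta}{\beta d}.
\end{equation}
Moreover,
\begin{equation}\label{K2}
K_q(w)=\Re\frac{w^{q+1}}{(q+1)(w-1)}+O\Bigl(\frac{|w|^{q+1}}{\rho^2d^2}\Bigr).
\end{equation}
\end{propos}

\begin{proof}
By symmetry we may assume $\eta:=\Im\lambda\geq0$. Let $\gamma$ be the path $\tau=\lambda-t+i\min\{t,\pi-\eta\}$, with $t$ decreasing from $+\infty$ to $0$. On $\gamma$ we have $0\leq\Im\tau\leq\pi$ and $|\tau|\geq d/\sqrt2$. Hence $|e^\tau-1|\gtrsim d\max\{1,e^{\Re\tau}\}$ there. Now
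\[
K_k(w)=\Re\int_\gamma\frac{e^{(k+1)\tau}}{e^\tau-1}\,d\tau,
\]
and the integrand is $O(d^{-1}e^{\beta\Re\tau})$. This gives \eqref{K1}. For $k=q$, integration by parts produces the main term of \eqref{K2} and the remainder
\[
\frac1{q+1}\Re\int_\gamma\frac{e^{(q+2)\tau}}{(e^\tau-1)^2}\,d\tau,
\]
whose integrand is $O(d^{-2}e^{(q+1)\Re\tau})$.
\end{proof}

The term of degree $\kappa$ needs separate treatment. Put $H(t):=t^\kappa/\kappa$ for $t\geq1$ if $\kappa=q$, and for $0<t<1$ if $\kappa=q+1$. Put $H(t):=0$ for all other $t>0$. Then
\begin{equation}\label{H}
0\leq H(t)\leq\kappa^{-1}t^\rho e^{-\delta|\log t|}.
\end{equation}

\begin{propos}\label{pK2}
Let $\sigma=x+iy$, $|y|\leq\pi\rho$, and $w=e^{\sigma/\rho}$.
\begin{enumerate}[\rm(i)]
\item If $|\sigma|\leq1/2$, then $K_q(w)\leq O(1)$.
\item If $1/2\leq|\sigma|\leq\rho$, then $e^{-x}K_q(w)=\Re(e^{iy}/\sigma)+O(|\sigma|^{-2}+\rho^{-1})$.
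\item If $|\sigma|\geq\rho/4$, then $|K_q(w)|\leq H(|w|)+O(\rho^{-1}e^{x-|x|/(2\rho)})$.
\end{enumerate}
\end{propos}

\begin{proof}
(i) Apply \eqref{K1} with $\beta=\rho$ on the circle $|\sigma|=1/2$, and use the maximum principle.

(ii) Apply \eqref{K2} with $\lambda=\sigma/\rho$. Since $|\lambda|\leq1$,
\[
\frac{e^{-x}w^{q+1}}{(q+1)(w-1)}=\frac{e^{iy}}{q+1}\,\frac{e^{(q+1-\rho)\lambda}}{e^\lambda-1}
=\frac{e^{iy}}{q+1}\Bigl(\frac\rho\sigma+O(1)\Bigr)=\frac{e^{iy}}\sigma+O\Bigl(\frac1\rho\Bigr).
\]

(iii) For $|w|\geq1$ we have $|K_q(w)-K_{\kappa-1}(w)|\leq H(|w|)$, and we apply \eqref{K1} with $k=\kappa-1$, $\beta=\rho-1/2$. For $|w|<1$ we have $|K_q(w)-K_\kappa(w)|\leq H(|w|)$, and we take $k=\kappa$, $\beta=\rho+1/2$.
\end{proof}

\section{Discrete balayage of a measure}\label{sB}

\subsection{Balayage and the canonical potential}
We work in the coordinate $\sigma$, where $z=e^{\sigma/\rho}$. The \emph{nodes} are the points of the lattice $\Lambda:=\ZZ+2\pi i\ZZ$. Their images lie on the rays $\arg z=2\pi l/\rho$, $l\in\ZZ$. The nodes with $\Re p=j$ form the $j$th \emph{column}. The \emph{cell} of a node $p$ is
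\[
\Pi_p:=\{p-x-iy\colon0\leq x<1,\ 0\leq y<2\pi\}.
\]
A \emph{window} is a closed disc $Q$ of radius $\rho/2$ in the $\sigma$-plane. We write $Q'$ for the concentric closed disc of radius $\rho/4$. The map $\sigma\mapsto e^{\sigma/\rho}$ is injective on $Q$, so a measure $\nu$ on $\CC$ lifts to a measure $\nu_Q$ on $Q$.

\begin{definition}
The \emph{discrete balayage} of a positive measure $\nu$ in the window $Q$ is the complex charge $a^Q$ on $\Lambda$ given by
\[
a^Q_p:=\int_{\Pi_p\cap Q}e^{-\tau}\,d\nu_Q(\tau).
\]
The \emph{Cauchy transform} of a finitely supported charge $a$ on $\Lambda$ is
\[
\Ca a(p):=\sum_{p'\neq p}\frac{a_{p'}}{p-p'},\qquad p\in\Lambda.
\]
\end{definition}

In the $z$-plane, the mass at $\zeta=e^{\tau/\rho}$ is moved to $t=e^{p/\rho}$ and multiplied by $(t/\zeta)^\rho=e^{p-\tau}$; compare \eqref{Pq}. The total received by $t$ is then divided by $|t|^\rho=e^p$.

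We shall need the quantities
\begin{gather*}
m_j:=e^{-j}\nu\bigl(\{e^{(j-1)/\rho}<|\zeta|\leq e^{j/\rho}\}\bigr),\qquad
W_j:=\Bigl(\frac1{1+j^2}+\frac1\rho\Bigr)e^{-|j|/(2\rho)},\\
\mathcal R(x):=e^{-x}\int H\bigl(e^{x/\rho}/|\zeta|\bigr)\,d\nu(\zeta).
\end{gather*}
Clearly
\begin{equation}\label{col}
\sum_{\Re p=j}|a_p^Q|\leq e\,m_j,\qquad\sum_{j\in\ZZ}W_je^{|j|/(4\rho)}\lesssim1.
\end{equation}

\begin{theorem}\label{thB}
Let $\nu$ be a positive measure of order $\rho$ on $\{|\zeta|>1\}$. Let $\sigma=x+iy\in Q'\cap\Pi_p$ and $j=\Re p$. Then
\begin{equation}\label{B}
e^{-x}U^\nu(e^{\sigma/\rho})-\Re\bigl(e^{iy}\Ca a^Q(p)\bigr)\leq\mathcal R(x)+O\bigl((W*m)_j\bigr).
\end{equation}
If $\nu_Q$ has no mass in the disc $|\tau-\sigma|<1/2$, the same bound holds for the modulus of the left-hand side.
\end{theorem}

\begin{proof}
The left-hand side is an integral with respect to $\nu$, and we estimate the integrand at a point $\zeta=e^{\tau/\rho}$. Let $\tau\in\Pi_{p'}$ and $k=\Re p'$, so that $|e^{-\tau}|\asymp e^{-k}$.

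Suppose first that $\tau$ can be chosen in $Q$. Then $|\sigma-\tau|\leq3\rho/4$, so $W_{j-k}\gtrsim(1+(j-k)^2)^{-1}+\rho^{-1}$. The integrand is
\[
e^{-x}K_q\bigl(e^{(\sigma-\tau)/\rho}\bigr)-\Re\frac{e^{iy}e^{-\tau}}{p-p'},
\]
where $1/(p-p')$ is read as $0$ if $p'=p$.

If $|\sigma-\tau|\geq1/2$, Proposition \ref{pK2}(ii) gives
\[
e^{-x}K_q\bigl(e^{(\sigma-\tau)/\rho}\bigr)=\Re\frac{e^{iy}e^{-\tau}}{\sigma-\tau}+O(e^{-k}W_{j-k}).
\]
Also $|(\sigma-\tau)-(p-p')|<7$, whence
\[
\Bigl|\frac1{\sigma-\tau}-\frac1{p-p'}\Bigr|\lesssim\frac1{1+(j-k)^2}.
\]
So the integrand is $O(e^{-k}W_{j-k})$. If $|\sigma-\tau|<1/2$, then $|j-k|\leq1$, and Proposition \ref{pK2}(i) gives the same bound from above.

Suppose now that no choice of $\tau$ lies in $Q$. Take the one with $|\Im(\sigma-\tau)|\leq\pi\rho$. Then $|\sigma-\tau|\geq\rho/4$, and $\zeta$ does not contribute to $a^Q$. By Proposition \ref{pK2}(iii) the modulus of the integrand is at most $e^{-x}H(e^{x/\rho}/|\zeta|)+O(e^{-k}W_{j-k})$. Integration proves both assertions.
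\end{proof}

\subsection{An upper estimate of the Cauchy transform}
For distinct points $z_1,z_2,z_3$, let $\mathsf c(z_1,z_2,z_3)$ be the reciprocal of the radius of the circle through them, or $0$ if they are collinear. It equals four times the area of the triangle divided by the product of its sides, and it is at most $2/\operatorname{diam}\{z_1,z_2,z_3\}$. Melnikov's identity \cite{Mel} states that
\[
\sum_{(i,j,k)}\frac1{(z_i-z_j)\overline{(z_i-z_k)}}=\mathsf c(z_1,z_2,z_3)^2,
\]
where the sum is over the six permutations of $(1,2,3)$. For a finitely supported charge $b\geq0$ it follows that
\begin{equation}\label{Mel}
\sum_pb_p|\Ca b(p)|^2=\sum_{p\neq p'}\frac{b_pb_{p'}^2}{|p-p'|^2}+\sum_{\{p,p',p''\}}\mathsf c(p,p',p'')^2\,b_pb_{p'}b_{p''}.
\end{equation}
The last sum is over unordered triples of distinct nodes.

\begin{propos}\label{pC}
Let $g\geq0$ be a finitely supported charge on $\Lambda$, carried by $L$ consecutive columns, and let $g^{(j)}:=\sum_{\Re p=j}g_p$. If $|a_p|\leq g_p$ for all $p$, then
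\[
\sum_pg_p|\Ca a(p)|^2\lesssim\log(2L)\sum_j\bigl(g^{(j)}\bigr)^3.
\]
\end{propos}

\begin{proof}
Suppose first that $g\leq b\leq3g$. Distinct nodes are at distance at least $1$. So \eqref{Mel} gives
\[
\sum_pg_p|\Ca b(p)|^2\lesssim\sum_{j,j',j''}\frac{g^{(j)}g^{(j')}g^{(j'')}}{\max\{1,\operatorname{diam}\{j,j',j''\}\}^2},
\]
with the indices running over the $L$ columns. By the arithmetic--geometric mean inequality and symmetry, the right-hand side is at most
\[
\sum_j\bigl(g^{(j)}\bigr)^3\sum_{j',j''}\frac1{\max\{1,|j-j'|,|j-j''|\}^2}\lesssim\log(2L)\sum_j\bigl(g^{(j)}\bigr)^3.
\]
Finally, $a$ is a linear combination, with bounded coefficients, of the three charges $2g$, $2g+\Re a$ and $2g+\Im a$. Each of them lies between $g$ and $3g$.
\end{proof}

\subsection{Charges with large Cauchy transform}
Because of the upper limit in \eqref{defC}, an example must be large at every radius. We therefore need a pointwise converse of Proposition \ref{pC}. For $g=(g_0,\dots,g_{L-1})$ put
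\[
(\mathsf Bg)_j:=\sum_{k=0}^{L-1}\Bigl(\frac1{1+(j-k)^2}+\frac1L\Bigr)g_k.
\]

\begin{propos}\label{pE}
Let $L=3^s$, where $s\geq1$ is an integer. There are nodes $p_0,\dots,p_{L-1}$ with $\Re p_j=j$ and $|p_j|\leq4L$, and charges $a,b$ on these nodes, not both zero, with the following property. If $a_j,b_j$ are their values at $p_j$ and $g_j:=|a_j|+|b_j|$, then
\begin{equation}\label{E}
\max\bigl\{|\Ca a(p_j)|,|\Ca b(p_j)|\bigr\}\gtrsim\sqrt s\,(\mathsf Bg)_j\qquad\text{whenever }g_j>0.
\end{equation}
\end{propos}

\begin{proof}
Write $j=\sum_{k<s}d_k3^k$ with digits $d_k\in\{0,1,2\}$, and put
\[
p_j:=j+2\pi i\sum_{k\colon d_k=1}3^k.
\]
Fix $k<s$. Consider three indices whose digits agree in all places above $k$ and equal $0,1,2$ in place $k$. There are $3^{s-k-1}27^k$ such triples. After a translation and division by $3^k$, the three nodes lie in the rectangles
\[
[0,1]\times[0,\pi],\qquad[1,2]\times[2\pi,3\pi],\qquad[2,3]\times[0,\pi].
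\]
The resulting triangle has area at least $\pi/2$ and sides at most $10$. So the original triple has $\mathsf c\gtrsim3^{-k}$. Let $\mathbf1$ be the charge equal to $1$ at every $p_j$. Summing over $k$ in \eqref{Mel}, we get
\begin{equation}\label{one}
\|\Ca\mathbf1\|^2:=\sum_j|\Ca\mathbf1(p_j)|^2\gtrsim sL.
\end{equation}

Now consider the bilinear form
\[
\Gamma(a,b):=\sum_jb_j\,\Ca a(p_j)=-\sum_ja_j\,\Ca b(p_j).
\]
Let $\mu$ be the maximum of $\Re\Gamma(a,b)$ on the set $\langle\mathsf Bg,g\rangle=1$. This set is compact, since $\|g\|^2\leq\langle\mathsf Bg,g\rangle\leq5\|g\|^2$ for $g\geq0$. By homogeneity,
\begin{equation}\label{var}
\Re\Gamma(a,b)\leq\mu\langle\mathsf Bg,g\rangle\qquad\text{for all }a,b.
\end{equation}
For $a=\mathbf1$ and $b_j=\sqrt L\,\overline{\Ca\mathbf1(p_j)}/\|\Ca\mathbf1\|$ we have $\Gamma=\sqrt L\,\|\Ca\mathbf1\|$ and $\|g\|^2\leq4L$. Hence $\mu\gtrsim\sqrt s$ by \eqref{one}.

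Take a maximizing pair $a,b$, for which \eqref{var} is an equality. Replace one coordinate $b_j$ by $tb_j$, $t>0$, and differentiate at $t=1$. Since $\mathsf B$ is symmetric, we obtain
\[
\Re\bigl(b_j\,\Ca a(p_j)\bigr)=2\mu|b_j|(\mathsf Bg)_j.
\]
Thus $|\Ca a(p_j)|\geq2\mu(\mathsf Bg)_j$ if $b_j\neq0$. In the same way, $|\Ca b(p_j)|\geq2\mu(\mathsf Bg)_j$ if $a_j\neq0$. This proves \eqref{E}.
\end{proof}

\begin{remark}
For nodes on one line the last sum in \eqref{Mel} vanishes. This is why the factor $\sqrt{\log\rho}$ cannot be seen when the zeros lie on one ray.
\end{remark}

\section{Growth of subharmonic and entire functions}\label{sG}

\subsection{An upper estimate for subharmonic functions}

\begin{theorem}\label{thU}
Let $v$ be subharmonic on $\CC$ of order $\rho$, and let $M_v(r):=\max_{|z|=r}v(z)$. Then
\[
\liminf_{r\to\infty}\frac{M_v(r)}{\nu_v^{\rad}(r)}\leq\frac1\delta+O\bigl(\sqrt{\log2\rho}\,\bigr).
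\]
\end{theorem}

\begin{proof}
Let $\nu$ be as in \eqref{WH}, and put $\nn(x):=e^{-x}\nu^{\rad}(e^{x/\rho})$. Then $\nn(x)=0$ for $x\leq0$, and
\begin{equation}\label{ord}
\limsup_{x\to+\infty}x^{-1}\log\nn(x)=0.
\end{equation}
Also $m_j\leq\nn(j)$, and by the monotonicity of $\nu^{\rad}$,
\begin{equation}\label{mon}
e^{-1}\nn(j-1)\leq\nn(x)\leq e\,\nn(j),\qquad j-1\leq x\leq j.
\end{equation}

Let $E(x):=\rho^{-1}e^{-\delta|x|/\rho}$ for $x>0$ if $\kappa=q$, and for $x<0$ if $\kappa=q+1$. Let $E:=0$ on the other half-axis. Integration by parts gives
\begin{equation}\label{R}
\mathcal R=E*\nn\pm\nn/\kappa\leq E*\nn+\nn.
\end{equation}

We use the windows centred at the points of $\frac\rho4(\ZZ+i\ZZ)$ with imaginary part in $[-4\rho,4\rho]$. The corresponding discs $Q'$ cover the strip $|y|\leq\pi\rho$. Let $I(Q)$ be the set of integers $j$ for which $Q$ meets the strip $j-1<x\leq j$. It consists of at most $\rho+2$ consecutive integers, and each $j$ belongs to $O(1)$ of these sets.

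For each $j$, let $G_j$ be the largest of the finitely many numbers $|\Ca a^Q(p)|$ with $\Re p=j$ and $\Pi_p\cap Q'\neq\varnothing$. Let it be attained at $(Q_j,p_j)$. For a fixed $Q$, apply Proposition \ref{pC} to $a^Q$. As $g$ take $|a^Q|$ with an extra mass $\nn(j)$ at $p_j$ for every $j$ such that $Q_j=Q$. By \eqref{col},
\begin{equation}\label{loc}
\sum_{j\colon Q_j=Q}\nn(j)G_j^2\lesssim\log(2\rho)\sum_{j\in I(Q)}\nn(j)^3.
\end{equation}

Fix $0<\e<\delta/2$. For a positive integer $J$ put
\[
\psi(x):=e^{-\e|x-J|/\rho},\qquad S:=\int\psi\,\nn^3\,dx.
\]
By \eqref{ord} and \eqref{mon}, $S$ is finite and $\nn(J)^3\leq\sum_j\psi(j)\nn(j)^3\lesssim S$. The weight $\psi$ varies by a bounded factor on each $I(Q)$. Hence \eqref{loc} gives $\sum_j\psi(j)\nn(j)G_j^2\lesssim S\log2\rho$, and by the Cauchy--Schwarz inequality
\begin{equation}\label{S1}
\sum_j\psi(j)\nn(j)^2G_j\lesssim S\sqrt{\log2\rho}.
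\end{equation}
Next,
\[
\psi(x)\nn(x)^2\nn(x-t)\leq e^{\e|t|/\rho}\Bigl(\tfrac23\psi(x)\nn(x)^3+\tfrac13\psi(x-t)\nn(x-t)^3\Bigr).
\]
Together with the definition of $E$ and with \eqref{col}, this yields
\begin{equation}\label{S2}
\int\psi\,\nn^2\,(E*\nn)\,dx\leq\frac S{\delta-\e},\qquad\sum_j\psi(j)\nn(j)^2(W*m)_j\lesssim S.
\end{equation}

Suppose now that $\lambda>0$ and $M_v(r)\geq\lambda\nu_v^{\rad}(r)$ for all large $r$. By \eqref{WH}, Theorem \ref{thB} and \eqref{R}, for all $x>0$ and $j=\lceil x\rceil$,
\[
\lambda\nn(x)\leq\nn(x)+(E*\nn)(x)+G_j+O\bigl((W*m)_j\bigr)+O_{v,\lambda}(e^{-\delta x/\rho}).
\]
The last term covers both the error in \eqref{WH} and the initial range of $x$. Multiply by $\psi\nn^2$ and integrate. For the last term use \eqref{ord} and $\psi(x)\leq e^{\e(x-J)/\rho}$. For the others use \eqref{mon}, \eqref{S1} and \eqref{S2}. We get
\[
\lambda S\leq\Bigl(\frac1{\delta-\e}+O\bigl(\sqrt{\log2\rho}\,\bigr)\Bigr)S+O_{v,\lambda,\e}(e^{-\e J/\rho}).
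\]
By \eqref{ord} and \eqref{mon} there is a sequence $J\to\infty$ with $\nn(J)=e^{o(J)}$. Along it the last term is $o(S)$. Divide by $S$, let $J\to\infty$, and then let $\e\to0$.
\end{proof}

\subsection{Entire functions with a prescribed balayage}

\begin{theorem}\label{thL}
There is an absolute constant $A_1$ with the following property. If $\delta\sqrt{\log\rho}\geq A_1$, then some entire function $f$ of order $\rho$ satisfies
\[
\liminf_{r\to\infty}\frac{\log M(r,f)}{n(r,f)}\gtrsim\sqrt{\log\rho}.
\]
\end{theorem}

\begin{proof}
Since $\delta\leq1/2$, we may assume $\rho\geq140$. Let $L=3^s$ be the largest power of $3$ not exceeding $\rho/20$, so that $s\asymp\log\rho$. Take $p_j,a,b,g$ from Proposition \ref{pE}. Put $D:=q+1$ and $h:=2\pi i[\rho/2]$.

For each integer $l\geq1$ and each $j$ with $a_j\neq0$, choose $\tau\in\Pi_{lD+p_j}$ such that
\[
\Re\tau=lD+j,\qquad\arg e^{-\tau}=\arg a_j.
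\]
This is possible because the cell has height $2\pi$. Place a zero of multiplicity $[\,|a_j|e^{lD+j}]$ at $e^{\tau/\rho}$. Do the same for $b_j\neq0$, using the cell $\Pi_{lD+h+p_j}$. Let $\nu$ be the counting measure of all these zeros. Then $\nu^{\rad}(r)\asymp_\rho r^\rho$ for large $r$. So the canonical product $f$ has order $\rho$, and $\log|f|=U^\nu$.

Consider the windows centred at the points $lD$ and $lD+h$. The cells attached to a centre lie in its disc $Q'$, because $4L+7\leq\rho/4$. Distinct centres are at distance at least $\rho$, even modulo $2\pi i\rho$. So each window contains only its own zeros. The balayage of $\nu$ in it is the translate of $a$ or of $b$, with an error of at most $e^{-lD}$ at each of the $L$ nodes. Also $m_{lD+j}\leq g_j$ for $0\leq j<L$, and all other $m_k$ vanish.

Let $J=lD+j$ with $g_j>0$, and put $x:=J-1/2$. If $l'\neq l$ and $0\leq k<L$, then $|J-(l'D+k)|\geq|l-l'|\rho/2$. Treating $l'=l$ and $l'\neq l$ separately, we find
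\begin{equation}\label{err}
e^{-J}n(e^{J/\rho},f)=\sum_{k\leq J}e^{k-J}m_k\lesssim(W*m)_J\lesssim(\mathsf Bg)_j.
\end{equation}
Similarly, by \eqref{H},
\[
\mathcal R(x)\lesssim\frac1\rho\sum_ke^{-\delta|J-k|/\rho}m_k\lesssim\frac1{\delta\rho}\sum_kg_k\leq\frac1\delta(\mathsf Bg)_j.
\]

Of the two windows with index $l$, take the window $Q$ whose charge gives the maximum in \eqref{E}. Let $p$ be the corresponding translate of $p_j$. Choose $y$ so that $\sigma=x+iy\in\Pi_p$ and $e^{iy}\Ca a^Q(p)\geq0$. The lifted zeros have integer real parts, so none of them is closer than $1/2$ to $\sigma$. The second assertion of Theorem \ref{thB} now gives, with an absolute constant $c>0$,
\[
e^{-x}\log|f(e^{\sigma/\rho})|\geq\bigl(c\sqrt s-O(1/\delta)\bigr)(\mathsf Bg)_j-o(1),\qquad l\to\infty.
\]
Here $(\mathsf Bg)_j$ is positive and does not depend on $l$. If $A_1$ is large enough, the right-hand side exceeds $\frac c2\sqrt s\,(\mathsf Bg)_j$ for all large $l$. By \eqref{err},
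\[
\log M(r,f)\gtrsim\sqrt s\;n(r,f)\qquad\text{for }r=e^{J/\rho}.
\]
The function $n(r,f)$ can jump only at these radii, and $M(r,f)$ increases. So the inequality holds for all large $r$.
\end{proof}

\subsection{Proof of Theorem A1}\label{pA1}
By \eqref{defC},
\[
\frac1{C(\rho)}=\sup_f\ \liminf_{r\to\infty}\frac{\log M(r,f)}{n(r,f)}.
\]
The upper bound follows from Theorem \ref{thU} with $v=\log|f|$ and from \eqref{del}. The bound $1/C(\rho)\geq\pi/|\sin\pi\rho|$ is the classical one in \eqref{old}. If $\delta\sqrt{\log\rho}<A_1$, it implies $1/C(\rho)\geq1/\delta>\sqrt{\log\rho}/A_1$. Otherwise Theorem \ref{thL} applies.\qed

\subsection{Proof of Theorem A2}\label{pA2}
Let $\e>0$ be small and $\zeta(t):=t^{1+i\e}$. Let $f$ be the canonical product with zeros $\zeta(k^{1/\rho})$, $k\geq1$. It has order $\rho$, and $n(r,f)=[r^\rho]$. Put
\[
\lambda:=\frac\rho{1+i\e},\qquad\theta:=\pi+\frac{\pi q}\rho\in(0,2\pi),\qquad z:=\zeta(r)e^{i\theta},\qquad w:=\frac z{\zeta(t)}.
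\]
The point $w$ stays on a fixed spiral that misses $1$, so $|w-1|\gtrsim_{\rho,\e}\max\{1,|w|\}$. Integration by parts gives
\[
\log|f(z)|=\Re\int_0^\infty[t^\rho]\,\frac{w^{q+1}}{w-1}\,(1+i\e)\frac{dt}t.
\]
Replacing $[t^\rho]$ by $t^\rho$ costs $O_{\rho,\e}(r^q)$, since $\int_0^\infty\min\{1,t^\rho\}\,t^{-q-1}dt<\infty$.

In the plane cut along the spiral $\zeta(t)$, $t\geq0$, define $(\zeta(t)e^{i\varphi})^\lambda:=t^\rho e^{i\lambda\varphi}$ for $0\leq\varphi\leq2\pi$. The new integral is taken along the side $\varphi=0$ of the cut. The residue theorem in the cut plane evaluates it:
\[
z^{q+1}\int\frac{\zeta^{\lambda-q-1}}{z-\zeta}\,d\zeta=\frac{-2\pi iz^\lambda}{1-e^{2\pi i\lambda}}=r^\rho\,\frac{\pi e^{i\lambda(\theta-\pi)}}{\sin\pi\lambda}.
\]
The small and large circles do not contribute, because $q<\rho<q+1$. As $\e\to0$,
\[
e^{i\lambda(\theta-\pi)}=(-1)^q(1+\pi q\e)+O_\rho(\e^2),\qquad
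\frac1{\sin\pi\lambda}=\frac{1+i\pi\rho\e\cot\pi\rho}{\sin\pi\rho}+O_\rho(\e^2).
\]
Therefore
\[
\liminf_{r\to\infty}\frac{\log M(r,f)}{n(r,f)}\geq\frac\pi{|\sin\pi\rho|}\bigl(1+\pi q\e+O_\rho(\e^2)\bigr).
\]
Since $q\geq1$, this exceeds $\pi/|\sin\pi\rho|$ for small $\e$.\qed

\section{Integral means of the potential of a charge}

Theorem \ref{thB} represents a potential as a rapidly oscillating factor times a complex amplitude. In this section we use the same idea in terms of Fourier series. Norms are taken on $[0,2\pi]$ with respect to $d\theta/2\pi$.

\subsection{Averaging the oscillating factor}

\begin{propos}\label{pF}
Let $F$ be a trigonometric polynomial of degree at most $3\kappa/2$, and let $X>0$. Then
\[
\|\Re(e^{i\kappa\theta}F)\|_1\leq\frac1\pi\Bigl(X+\frac{\|F\|_2^2}X\Bigr)+O\Bigl(\frac{\|F'\|_2^2}{\kappa^2X}\Bigr).
\]
\end{propos}

\begin{proof}
Fix a smooth $\chi_0$ on $[0,\infty)$ with $0\leq\chi_0(t)\leq t$, equal to $0$ for $t\leq1/8$ and to $t$ for $t\geq1/4$. Put $\chi(t):=X\chi_0(t/X)$ and $\Phi_l(Z):=\chi(|Z|)(Z/|Z|)^{2l}$. For $l\neq0$ the function $\Phi_l$ is smooth on $\CC$, with second derivatives $O(l^2/X)$.

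We have $|\cos\varphi|=2/\pi+\sum_{l\neq0}d_le^{2il\varphi}$ with $d_l=O(l^{-2})$. Hence
\[
|\Re(e^{i\kappa\theta}F)|\leq\Bigl(|F|-\chi(|F|)+\frac2\pi\chi(|F|)\Bigr)+\sum_{l\neq0}d_l\Phi_l(F)e^{2il\kappa\theta}.
\]
The expression in parentheses equals $2|F|/\pi$ if $|F|\geq X/4$, and is at most $X/4$ otherwise. In both cases it is at most $(X+|F|^2/X)/\pi$.

For $l\neq0$, integration by parts gives
\[
\int\Phi_l(F)e^{2il\kappa\theta}d\theta=\frac i{2l\kappa}\int\bigl(\partial\Phi_l(F)F'+\bar\partial\Phi_l(F)\overline{F'}\,\bigr)e^{2il\kappa\theta}d\theta.
\]
The frequencies of $F'e^{2il\kappa\theta}$ and $\overline{F'}e^{2il\kappa\theta}$ have modulus at least $|l|\kappa/2$. So these functions have periodic primitives of $L^2$ norm at most $2\|F'\|_2/(|l|\kappa)$. A second integration by parts and the Cauchy--Schwarz inequality bound the integral by $O(\|F'\|_2^2/(\kappa^2X))$, uniformly in $l$. It remains to sum over $l$.
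\end{proof}

\subsection{An estimate at P\'olya peaks}

\begin{theorem}\label{thN}
Let $\nu$ be a real charge of order $\rho$ on $\{|\zeta|>1\}$, and let $N(r):=\int_0^r|\nu|^{\rad}(t)\,dt/t$. There is a sequence $r\to\infty$ along which $r^q=o(N(r))$ and
\[
\|U^\nu(re^{i\theta})\|_1\leq\Bigl(\frac{2\rho}{|\sin\pi\rho|}+O(1)\Bigr)N(r).
\]
\end{theorem}

\begin{proof}
\emph{Choice of radii.} Let $0<\e<\min\{\delta,1/10\}$ and $\phi(s):=\log N(e^s)-\rho s$. Then $\limsup_{s\to+\infty}\phi(s)/s=0$. Choose a large $s_0$ with $\phi(s_0)\geq-\e s_0/2$, and let $s_1$ maximize $\phi(s)-\e|s-s_0|$. Then
\[
\phi(s)\leq\phi(s_1)+\e|s-s_1|\quad\text{for all }s,\qquad\phi(s_1)\geq-\e s_1/2+\e|s_1-s_0|/2.
\]
So $r:=e^{s_1}\to\infty$ as $s_0\to\infty$, and $N(r)\geq r^{\rho-\e/2}$. The function $\mathcal N(t):=N(re^t)/N(r)$ satisfies
\[
\mathcal N(0)=1,\qquad\mathcal N(t)\leq e^{\rho t+\e|t|}.
\]
The measure $d\mathcal N'$ is the image of $|\nu|/N(r)$ under $\zeta\mapsto\log(|\zeta|/r)$.

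\emph{Fourier coefficients.} This step follows Miles and Shea \cite{MS}. Let $c_m$ be the Fourier coefficients of $u(\theta):=U^\nu(re^{i\theta})/N(r)$. For $\zeta=re^{t+i\varphi}$ and $m\geq0$, the $m$th coefficient of $K_q(re^{i\theta}/\zeta)$ is $e^{-im\varphi}\gamma_m(t)$. Here, with $t^-:=\max\{-t,0\}$,
\[
\gamma_0=t^-,\qquad\gamma_m=\frac{\sinh(mt^-)}m\quad(1\leq m\leq q),\qquad\gamma_m=-\frac{e^{-m|t|}}{2m}\quad(m>q).
\]
Two integrations by parts give $|c_0|\leq1$ and, for $1\leq m\leq q$,
\[
|c_m|\leq1+m^2\int\gamma_m\,\mathcal N\,dt\leq1+\frac{m^2}{(\rho-\e)^2-m^2}.
\]
In the same way, for $\beta>\rho+\e$,
\begin{equation}\label{exp}
\int e^{-\beta|t|}d\mathcal N'(t)\leq\beta^2\Bigl(\frac1{\beta-\rho-\e}+\frac1{\beta+\rho-\e}\Bigr)-2\beta.
\end{equation}
Hence for each fixed $m\geq1$, uniformly in $r$,
\begin{equation}\label{cm}
|c_m|\leq\frac{\rho^2}{|\rho^2-m^2|}+o(1),\qquad\e\to0.
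\end{equation}

\emph{High frequencies.} For fixed $t$, the sequence $b_m:=e^{-m|t|}/(2m)$, $m\geq2\kappa$, is convex and decreases to $0$. Extend it linearly to $0\leq m<2\kappa$. It remains convex, and
\[
b_0=b_{2\kappa}+2\kappa(b_{2\kappa}-b_{2\kappa+1})\leq(2+2\kappa|t|)b_{2\kappa}\lesssim\kappa^{-1}e^{-1.8\kappa|t|}.
\]
A convex sequence decreasing to $0$ defines a nonnegative integrable function $\Psi_t$ with Fourier coefficients $b_{|m|}$ \cite[Ch.~V, (1.5)]{Zyg}. In particular $\|\Psi_t\|_1=b_0$. Put
\[
u_1(\theta):=-\frac1{N(r)}\int\Psi_t(\theta-\varphi)\,d\nu(re^{t+i\varphi}).
\]
Since $\rho+\e\leq1.6\kappa$, estimate \eqref{exp} with $\beta=1.8\kappa$ gives $\|u_1\|_1\lesssim1$. The functions $u$ and $u_1$ have the same Fourier coefficients for $|m|\geq2\kappa$.

Let $V$ be the de la Vall\'ee Poussin kernel whose coefficients $V_m$ equal $1$ for $|m|\leq2\kappa$, vanish for $|m|\geq2\kappa+\lceil\kappa/2\rceil$, and are linear in between. Then $\|V\|_1\leq9$, and so
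\begin{equation}\label{high}
\|u-V*u\|_1=\|u_1-V*u_1\|_1\lesssim1.
\end{equation}

\emph{The main part.} We have $V*u=c_0+\Re(e^{i\kappa\theta}F)$, where
\[
F:=2\sum_{m\geq1}V_mc_me^{i(m-\kappa)\theta}
\]
has degree less than $3\kappa/2$. Put $X:=\pi\rho/|\sin\pi\rho|$, so that $X\geq\pi\rho$. Parseval's identity for $\cos\rho(\theta-\pi)$ gives
\[
4\sum_{m\geq1}\frac{\rho^4}{(\rho^2-m^2)^2}=X^2\Bigl(1+\frac{\sin2\pi\rho}{2\pi\rho}\Bigr)-2\leq X^2+X-2.
\]
Also $|m-\kappa|\leq2|m-\rho|$ for all integers $m$. Only finitely many $c_m$ enter $F$. So by \eqref{cm} we can fix $\e$, depending on $\rho$, such that
\[
\|F\|_2^2\leq X^2+X,\qquad\|F'\|_2^2\lesssim\rho^3.
\]
Proposition \ref{pF} and \eqref{high} now give $\|u\|_1\leq2X/\pi+O(1)$.
\end{proof}

\subsection{Proof of Theorem A3}\label{pA3}
The first inequality follows from the formula for $k_0$, because $\sin\pi\alpha\geq\alpha$ for $0\leq\alpha\leq1/2$. The second is Lindel\"of's example.

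For the third, let $f$ be meromorphic of order $\rho$, and take $\nu$ from \eqref{WH} with $v=\log|f|$. Then $N(r,0,f)+N(r,\infty,f)=N(r)+O_f(\log r)$. By Jensen's formula and \eqref{WH},
\[
2T(r,f)=\|U^\nu(re^{i\theta})\|_1+N(r)+O_f(r^q).
\]
Along the sequence of Theorem \ref{thN} we therefore have, for large $r$,
\[
T(r,f)\leq\Bigl(\frac\rho{|\sin\pi\rho|}+O(1)\Bigr)\bigl(N(r,0,f)+N(r,\infty,f)\bigr),
\]
with an absolute constant in $O(1)$.\qed

\end{document}
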